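\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Question}{Question}
\newtheorem{Def}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{Remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Examples of critical graphs with minimum degree\\ of the largest possible order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Simonovits and Toft constructed $4$-critical graphs on $n$ vertices with minimum degree of order $n^{1/3}$. Erd\H os asked whether the minimum degree of such a graph can be linear in~$n$. We prove that its largest possible order is $n/\log n$. Our examples also have vertex connectivity of this order, which proves a conjecture of Dirac, and they can be made free of short odd cycles. For $5$-critical graphs we show that linear minimum degree is possible. The main construction resembles Bogdanov's join of two graphs.
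\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph. We write $\delta(G)$ and $\Delta(G)$ for its minimum and maximum degree, $\kappa(G)$ for its vertex connectivity, and $\chi(G)$ for its chromatic number. All logarithms are binary.

\begin{Def}
A graph $G$ is {\em $k$-critical} if $\chi(G)=k$ and every proper subgraph of~$G$ is $(k-1)$-colorable.
\end{Def}

The $3$-critical graphs are the odd cycles. Dirac~\cite{dirac} noticed that two odd cycles of equal length, joined by all possible edges, form a $6$-critical graph in which every vertex is adjacent to more than half of the vertices. Adding universal vertices gives similar examples for all $k\geq 6$. For $k=4$ and $k=5$, Toft~\cite{toft70} found $k$-critical graphs with quadratically many edges, but these graphs have vertices of bounded degree. This leaves the following question. For $k=4$ it is an old problem of Erd\H os; see~\cite{erdos}, \cite[Problem~1032]{bloom}, and also~\cite[Chapter~5]{jt}.

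\begin{Question}
Let $k\in\{4,5\}$. Is there a constant $c>0$ such that, for infinitely many~$n$, some $k$-critical graph on $n$ vertices has minimum degree at least $cn$?
\end{Question}

To our knowledge, the best examples are still those found by Simonovits and by Toft in 1972.

\begin{Theorem}[\cite{sim,toft72}]
There is a constant $c>0$ such that, for infinitely many~$n$, some $4$-critical graph on $n$ vertices has minimum degree at least $cn^{1/3}$.
\end{Theorem}

The earlier upper bounds known to us are linear. For example, Luo, Ma, and Yang~\cite{lmy} proved that a large $4$-critical graph has fewer than $0.164n^2$ edges, so its minimum degree is less than $0.328n$.

There is a related conjecture of Dirac, which says that $r$-connected $4$-critical graphs exist for every~$r$. It is discussed by Dobrynin, Mel'nikov, and Pyatkin~\cite{dmp}, whose computer search gave examples up to $r=16$.

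In this paper we answer the Question for both values of $k$ and prove Dirac's conjecture. Our main result is the following construction.

\begin{Theorem}
\label{th-lower}
Let $H$ be a graph with $\chi(H)\geq 4$. For every sufficiently large~$n$ there is a $4$-critical graph $G$ on $n$ vertices which has a homomorphism to $H$ and satisfies
\begin{equation}
\delta(G)\geq\kappa(G)\geq \frac{n}{200\,|V(H)|\log n}.
\label{eq-lower}
\end{equation}
\end{Theorem}

One may simply take $H=K_4$. Other choices of $H$ exclude all odd cycles up to a prescribed length. The next theorem shows that the order in~\eqref{eq-lower} cannot be improved, so the answer to the question of Erd\H os is negative.

\begin{Theorem}
\label{th-upper}
Every $4$-critical graph $G$ on $n$ vertices satisfies
$$
\delta(G)\log\frac{\Delta(G)}2\leq 8n.
$$
In particular, $\delta(G)\leq (8+o(1))\,n/\log n$.
\end{Theorem}

For $k=5$ the answer is positive.

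\begin{Theorem}
\label{th-five}
For every $n\geq 25$ with $n\equiv 5\pmod{20}$ there is a $5$-critical graph on $n$ vertices with minimum degree at least $(n-15)/10$.
\end{Theorem}

Most of the work goes into Theorem~\ref{th-lower}. The construction resembles the join which Bogdanov~\cite{bogdanov} used to construct highly chromatic graphs with locally small chromatic number. The middle part of that join has two natural colorings, and each of its two ends rules out one of them. Our graph behaves similarly, but its middle part is thin and branches. One of the ends can then be spread over a dense set of edges, and the deletion of any one of these edges makes the graph colorable.

Section~\ref{sec-back} recalls the join and contains three simple lemmas. The construction is given in Section~\ref{sec-constr}, and its colorings are studied in Section~\ref{sec-prop}. Theorems~\ref{th-lower}, \ref{th-upper}, and~\ref{th-five} are proved in Sections~\ref{sec-lower}, \ref{sec-upper}, and~\ref{sec-five}, respectively.

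\section{Combinatorial background}
\label{sec-back}

By a {\em coloring} we mean an arbitrary assignment of colors to vertices. It is {\em proper} if no edge is monochromatic. Until Section~\ref{sec-five}, the colors are $1,2,3$, and we identify them with the vertices of~$K_3$. Whenever the letters $a$, $b$, $c$ denote colors in the same argument, these colors are distinct.

\subsection{Critical edges}

Let $J$ be a graph which is not $(k-1)$-colorable. We call its edge $e$ {\em critical} if $J-e$ is $(k-1)$-colorable; the value of $k$ will be clear from the context. The following observation allows us to ignore the edges which are not needed for our estimates.

\begin{Lemma}
\label{lem-crit}
Suppose that $J$ is not $(k-1)$-colorable and that each of its vertices lies on a critical edge. Then $J$ has a spanning $k$-critical subgraph containing all critical edges of~$J$.
\end{Lemma}

\begin{proof}
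A minimal subgraph of $J$ which is not $(k-1)$-colorable is $k$-critical. It is not contained in $J-e$ for any critical edge~$e$. Hence it contains all critical edges, and thus all vertices.
\end{proof}

\subsection{Products and Bogdanov's join}

The {\em product} $G_1\times G_2$ has vertex set $V(G_1)\times V(G_2)$, and two pairs are adjacent when they are adjacent in both coordinates. Both projections of the product are homomorphisms.

Bogdanov's join $G_1*_rG_2$ is built on the triples $(g_1,g_2,j)$, where $(g_1,g_2)$ is a vertex of $G_1\times G_2$ and $j\in\{0,\dots,r+1\}$ is a {\em level}. Two triples are adjacent if their pairs are adjacent and their levels differ by at most~$1$. After that, the coordinate $g_2$ is forgotten on level~$0$, and $g_1$ is forgotten on level $r+1$. Thus each of the two projections is defined everywhere except at one end.

By~\cite[Lemma~4.2]{bogdanov}, for $r\geq 2$ and graphs without isolated vertices, the neighborhood complex of $G_1*_rG_2$ has the homotopy type of the join of the neighborhood complexes of $G_1$ and~$G_2$. So Lov\'asz's bound~\cite{lovasz} shows that $K_3*_rK_3$ is not $3$-colorable, although a projection colors it properly once either end is removed. This graph resembles our construction.

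Our graph will be too thin for the topological argument. To force the two projections we use the following fact instead; its proof is included for completeness.

\begin{Lemma}[Greenwell and Lov\'asz~\cite{gl}]
\label{lem-gl}
Let $H$ be a connected graph with $\chi(H)\geq 4$. Up to a permutation of colors, the only proper $3$-coloring of $K_3\times H$ is the projection to~$K_3$.
\end{Lemma}

\begin{proof}
Let $f_h(i)$ be the color of $(i,h)$. If $hh'\in E(H)$, then $f_h(i)\neq f_{h'}(j)$ for all $i\neq j$. So a value taken twice by $f_h$ is not taken by $f_{h'}$. If every $f_h$ had a repeated value, these values would form a proper $3$-coloring of~$H$. Hence some $f_h$ is a bijection. The same inequalities now give $f_{h'}=f_h$ for all neighbors $h'$ of~$h$, and the claim follows by connectedness.
\end{proof}

\subsection{Labels}

Our levels will be the vertices of a connected graph $H$ with $\chi(H)\geq 4$.

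\begin{Def}
A {\em label} is a triple $(a,b,h)$ in which $a\neq b$ are colors and $h\in V(H)$. Its entries are called the {\em first color}, the {\em second color}, and the {\em level}. A label $(a',b',h')$ {\em follows} $(a,b,h)$ if $a'=b$ and $hh'\in E(H)$.
\end{Def}

If one label follows another, then they are adjacent in $K_3\times K_3\times H$.

\begin{Lemma}
\label{lem-reach}
For any labels $\lambda$ and $\lambda'$ there is a sequence of labels from $\lambda$ to $\lambda'$ in which each term follows the preceding one.
\end{Lemma}

\begin{proof}
Let $\lambda=(a,b,h)$ and $\lambda'=(a',b',h')$. In a connected nonbipartite graph, any two vertices are joined by walks of all sufficiently large lengths. So, for some~$\ell$, there are a walk $b=c_1,\dots,c_\ell=a'$ in~$K_3$ and a walk $h=h_0,\dots,h_\ell=h'$ in~$H$. Put $c_0=a$ and $c_{\ell+1}=b'$, and take the labels $(c_j,c_{j+1},h_j)$ for $0\leq j\leq\ell$.
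\end{proof}

\section{The main construction}
\label{sec-constr}

In this section and the next one, $H$ is a connected graph with $\chi(H)\geq 4$ and with a fixed perfect matching. The vertex matched to $h$ is denoted by~$\bar h$. Let $m=6|V(H)|$ be the number of labels, and let $L$ be a positive integer such that
\begin{equation}
d=\left\lfloor\frac{2^L}{L+4m+2}\right\rfloor\geq 1.
\label{eq-d}
\end{equation}
We construct a graph $J$ in four steps.

\smallskip
{\em Cells.} A {\em cell} with root label $\lambda$ is a labeled rooted tree of the following form. We start with a tree on $m$ {\em main} vertices in which every label occurs once, the root has label~$\lambda$, and the label of each child follows that of its parent. Such a tree exists by Lemma~\ref{lem-reach}. To the main vertex labeled $(a,b,h)$ we attach a new child labeled $(b,c,\bar h)$. These $m$ leaves are the {\em ports} of the cell; every label occurs on exactly one port. Finally, we may attach to the root up to $2m+1$ {\em spare} leaves whose labels follow~$\lambda$. They serve only to adjust the number of vertices.

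\smallskip
{\em Trees.} Fix $h^*\in V(H)$. For each $i\in\mathbb Z_4$ take a complete binary tree of depth~$L$ with root~$\rho_i$. Each root has first color~$1$. The roots $\rho_0,\rho_1$ have level~$h^*$, and $\rho_2,\rho_3$ have level~$\overline{h^*}$. If a vertex has first color $a$ and level~$h$, then its two children have level $\bar h$ and first colors $b$ and~$c$.

The vertices of depth less than $L$ are called {\em forks}. A fork has two second colors, namely both colors different from its first color. Let $X_i$ be the set of the $2^L$ vertices of depth~$L$. We give each $x\in X_i$ one second color, different from its first color. Then $x$ has a label, and we make it the root of a cell~$C_x$. The resulting tree is denoted by~$T_i$.

\smallskip
{\em Sections.} For $x\in X_i$, the {\em branch} $B(x)$ consists of the path from $\rho_i$ to~$x$ and the whole cell~$C_x$. A {\em section} of $T_i$ is a set of vertices which meets every branch in exactly one vertex. We fix a list of $L+4m+2$ sections of~$T_i$, with repetitions allowed:
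\begin{itemize}
\item for each depth less than~$L$, the set of forks of this depth;
\item for each label, the set of ports with this label;
\item $3m+1$ sections which consist of main and spare vertices and together contain all such vertices;
\item a section $S_i^*$ which consists of main vertices and contains every label.
\end{itemize}
The last two choices are possible because a cell has at most $3m+1$ main and spare vertices, and there are $2^L\geq m$ cells. Every vertex of $T_i$ lies in a listed section, and a listed section containing a port consists of ports only.

To each $y\in X_{i+1}$ we assign a listed section $S(y)$ of the preceding tree~$T_i$. By~\eqref{eq-d}, we can do this so that each listed section is assigned at least $d$ times.

\smallskip
{\em Edges.} The graph $J$ is obtained from the disjoint union of $Z=K_3\times H$ and $T_0,\dots,T_3$ by adding the following edges.
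\begin{itemize}
\item {\em Anchor edges.} Each vertex of a cell, with label $(a,b,h)$, is joined to $(c,\bar h)\in Z$.
\item {\em Root edges.} These are $\rho_0\rho_2$ and $\rho_1\rho_3$.
\item {\em Cross edges.} Let $y\in X_{i+1}$, and let $v\in S(y)$ have first color $a$ and level~$h$. For each second color $b$ of~$v$, we join $v$ to the port of $C_y$ labeled $(c,b,\bar h)$. We call $v$ the {\em tail} and the port the {\em head} of this edge.
\end{itemize}

\begin{Remark}
Identify $(c,h)\in Z$ with $(c,c,h)$. Then $Z$, the cells, and the anchor edges map homomorphically to $K_3\times K_3\times H$, so both projections to $K_3$ color this part properly. It corresponds to the middle of $K_3*_rK_3$. A fork is a vertex whose second coordinate is forgotten. The root edges rule out the first projection, and the cross edges rule out the second one.
\end{Remark}

\section{The properties of the construction}
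\label{sec-prop}

Given a coloring of~$J$, we say that a vertex of $T_i$ is {\em switched} if its color differs from its first color. We begin with the proper colorings.

\begin{Lemma}
\label{lem-chi}
The graph $J$ has a homomorphism to~$H$, and $J$ is not $3$-colorable.
\end{Lemma}

\begin{proof}
The homomorphism sends $(c,h)\in Z$ to~$h$, and every other vertex to its level.

Suppose that $J$ has a proper $3$-coloring. By Lemma~\ref{lem-gl}, we may assume that each $(c,h)\in Z$ has color~$c$. Because of its anchor edge, a switched vertex of a cell has its second color. This is the first color of all its children, so they are switched too. Similarly, the color of a switched fork is the first color of one of its children, and this child is switched. Hence, if $\rho_i$ is switched, then so is an entire branch of~$T_i$.

Each root edge has a switched end. Therefore $\rho_i$ and $\rho_{i+1}$ are both switched for some $i\in\mathbb Z_4$. Take switched branches $B(x)$ in $T_i$ and $B(y)$ in~$T_{i+1}$, and let $v$ be the vertex of $S(y)\cap B(x)$. Its color $b$ is one of its second colors. So $v$ is adjacent to a port of $C_y$ with second color~$b$. This port is switched and hence also has color~$b$, a contradiction.
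\end{proof}

Now we look for colorings with a single monochromatic edge. For $x\in X_i$ and $y\in X_{i+1}$, define a coloring $\varphi_{xy}$ as follows. A vertex $(c,h)\in Z$ gets color~$c$. The vertices of $C_x$ and $C_y$ get their second colors. A fork on $B(x)$ or $B(y)$ gets the first color of its child on that branch. All other vertices get their first colors. Thus the set of switched vertices is $B(x)\cup B(y)$.

Call a monochromatic cross edge {\em weak} if its color is the first color of its head, and {\em strong} if its color is the second color of its head. The next lemma removes the weak edges.

\begin{Lemma}
\label{lem-repair}
Let $x\in X_i$ and $y\in X_{i+1}$. Let $\psi$ be a coloring in which every port has its first or second color. Assume that either $\psi=\varphi_{xy}$, or $S(y)=S_i^*$ and $\psi$ agrees with $\varphi_{xy}$ outside~$C_y$. Then some ports can be recolored so that all weak edges become properly colored and no new monochromatic edge appears.
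\end{Lemma}

\begin{proof}
Throughout the proof, the words ``switched'' and ``weak'' refer to~$\psi$. All switched vertices lie in $B(x)\cup B(y)$. Let $R$ be the set of heads of weak edges. We give every port in $R$ its second color.

Consider $p\in R$. Suppose that it has label $(c,b,\bar h)$ and lies in a cell $C_w$ of~$T_{j+1}$. Let $v\in S(w)$ be the tail of a weak edge with head~$p$. Then $v$ has first color~$a$, while $\psi(v)=c$. So $v$ is switched. It follows that $j\in\{i,i+1\}$ and that $v$ is the only switched vertex of~$S(w)$.

If $v$ is not a fork, then its label is $(a,b,h)$, so it has neither its first nor its second color. Thus $v$ is either a fork, or a vertex of $C_y$ which is not a port. In both cases $S(w)$ contains no ports. We have shown that
\begin{equation}
\text{if a cell $C_w$ meets $R$, then $S(w)$ contains no ports.}
\label{eq-noports}
\end{equation}

It remains to check that no neighbor of $p$ has color $b$ after the recoloring. There are four kinds of neighbors.

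(i) The neighbor of $p$ in $Z$ has color~$a$.

(ii) The parent of $p$ has label $(a,c,h)$. So it has color $a$ or~$c$, unless $w=y$ and $\psi\neq\varphi_{xy}$. In the latter case $v\in S_i^*$ would be neither a fork nor a vertex of~$C_y$, which is impossible.

(iii) The tails of cross edges with head $p$ lie in~$S(w)$ and have first color~$a$. By~\eqref{eq-noports}, they are not recolored. The vertex $v$ has color~$c$, and the others have color~$a$.

(iv) The heads of cross edges with tail $p$ lie in $T_{j+2}$ and have label $(a,b,h)$. They are not switched, since $j+2\notin\{i,i+1\}$. The sections assigned to their cells contain the port~$p$, so by~\eqref{eq-noports} they are not recolored. Hence they have color~$a$.
\end{proof}

\begin{Lemma}
\label{lem-edges}
{\rm(a)} Every cross edge of $J$ is critical.

{\rm(b)} Let $y\in X_{i+1}$ and $S(y)=S_i^*$. Then every edge of $C_y$ which does not end in a spare leaf is critical. So is the anchor edge of every main vertex of~$C_y$.
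\end{Lemma}

\begin{proof}
We first determine the monochromatic edges of~$\varphi_{xy}$. The edges of $Z$ and the anchor edges are properly colored. So are the root edges, since each of them has exactly one switched end. Consider an edge of one of the trees. If the parent is not switched, then both ends have their first colors, which differ. If both ends are switched, then the parent has the first color of the child, and the child does not. If only the parent is switched, then it is a fork and has the first color of its other child. Thus only cross edges can be monochromatic, and each monochromatic edge is weak or strong.

Both ends of a strong edge are switched. Since $T_{i-1}$ has no switched vertices, the head lies in~$C_y$, and the tail is the vertex of $S(y)\cap B(x)$. The color of the tail then determines the head. Hence $\varphi_{xy}$ has exactly one strong edge, which we denote by~$e_{xy}$.

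\smallskip
(a) Let $e$ be a cross edge with tail~$v$, whose head lies in $C_y$ and has second color~$b$. Choose a branch $B(x)$ through~$v$. If $v$ is a fork, choose it through the child of $v$ with first color~$b$. Then $e=e_{xy}$. Lemma~\ref{lem-repair} turns $\varphi_{xy}$ into a proper coloring of $J-e$.

\smallskip
(b) Let $u$ be a main vertex or a port of~$C_y$, and let $D$ consist of $u$ and all its descendants. The set $D$ contains a port~$p$. Since $S_i^*$ contains every label, $p$ is the head of a cross edge. By the proof of~(a), this edge is $e_{xy}$ for some $x\in X_i$. Let $\psi$ be obtained from $\varphi_{xy}$ by giving all vertices of $D$ their first colors. A strong edge of $\psi$ would avoid~$D$, and so it would be a strong edge of $\varphi_{xy}$ other than~$e_{xy}$. Thus $\psi$ has no strong edges. Apart from weak edges, its only monochromatic edge joins $u$ to its parent. By Lemma~\ref{lem-repair}, this edge is critical.

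Finally, let $u$ be a main vertex with label $(a,b,h)$. In~$\psi$, its parent has color~$a$ and its children have color~$b$. Change the color of $u$ to~$c$. No strong edge appears, because the cross edges at $u$ have their heads in~$T_{i+2}$, where no vertex is switched. Now the only monochromatic edge which is not weak is the anchor edge of~$u$. By Lemma~\ref{lem-repair}, this edge is critical as well.
\end{proof}

\section{Proof of Theorem~\ref{th-lower}}
\label{sec-lower}

Take a component of $H$ which is not $3$-colorable, and attach a pendant edge to each of its vertices. The resulting graph $H'$ is connected, has a perfect matching, and has a homomorphism to~$H$. We apply the construction to~$H'$, so that $m\leq 12|V(H)|$.

Put $N_L=4(2m+1)2^L$. The graph $J$ has $m/2-4+N_L+s$ vertices, where the number $s$ of spare leaves can be any integer from $0$ to~$N_L$. Given a large~$n$, choose $L$ with $N_L\leq n+4-m/2<2N_L$, and then choose $s$ so that $J$ has $n$ vertices. Since $8(2m+1)\leq 194|V(H)|$, for large $n$ we have
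$$
d\geq (1-o(1))\,\frac{n}{8(2m+1)\log n}\geq\frac{n}{200\,|V(H)|\log n}.
$$

Every vertex of $T_i$ is the tail of at least $d$ cross edges, and every vertex of $Z$ is joined to a main vertex of each cell. So, by Lemmas~\ref{lem-crit}, \ref{lem-chi}, and~\ref{lem-edges}, the graph $J$ has a spanning $4$-critical subgraph $G$ which contains all edges listed in Lemma~\ref{lem-edges} and has a homomorphism to~$H$. We claim that $G-U$ is connected whenever $|U|<d$.

Fix $i\in\mathbb Z_4$. At least $d$ cells $C_y$ of $T_i$ satisfy $S(y)=S_{i-1}^*$, and one of them avoids~$U$. Its main vertices and ports lie in one component $Q_i$ of $G-U$. The anchor edges of these main vertices show that $Q_i$ contains $V(Z)\setminus U$. The ports of $T_i$ with a given label form a listed section, so they have at least $d$ common neighbors in~$G$. One of these neighbors lies outside~$U$. Since $Q_i$ contains a port of $T_i$ with each label, it contains all ports of $T_i$ outside~$U$.

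Every vertex of $T_i$ has at least $d$ neighbors among the ports of~$T_{i+1}$. Therefore $Q_{i+1}$ contains $V(T_i)\setminus U$, and in particular $Q_i=Q_{i+1}$. Hence $G-U$ is connected. Thus $\kappa(G)\geq d$, as required.
\qed

\begin{Remark}
The graph $H=(K_2*_{2r}K_2)*_{2r}K_2$ has $O(r^2)$ vertices. By~\cite[Lemmas~4.1 and~4.2]{bogdanov}, its balls of radius $r$ are bipartite and its neighborhood complex is homotopy equivalent to~$S^2$. So $\chi(H)\geq 4$ by~\cite{lovasz}. For fixed $r$ and large~$n$, Theorem~\ref{th-lower} then gives a $4$-critical graph with connectivity $\Omega\bigl(n/(r^2\log n)\bigr)$ and no odd cycle of length at most $2r+1$.
\end{Remark}

\section{Proof of Theorem~\ref{th-upper}}
\label{sec-upper}

We use the familiar fact that a majority vote of proper colorings is proper when the vote has a winner at every vertex. The idea of shrinking color lists along large neighborhoods goes back at least to Edwards's algorithm for $3$-coloring dense graphs~\cite{edwards}.

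Write $\delta=\delta(G)$ and $\Delta=\Delta(G)$. Let $z$ be a vertex of degree~$\Delta$, and let $N$ be the set of its neighbors. For $u\in N$, take a proper $3$-coloring of $G-zu$. It gives $z$ and $u$ the same color, which we may assume to be~$3$. Its restriction $\varphi_u$ to $G-z$ is a proper coloring in which $u$ is the only vertex of $N$ with color~$3$. For a nonempty set $I\subseteq N$ put
$$
\Lambda_I(v)=\{\varphi_u(v)\colon u\in I\},
\qquad
\Phi(I)=\sum_{v\neq z}\bigl(|\Lambda_I(v)|-1\bigr).
$$
Then $0\leq\Phi(I)\leq 2n$.

\begin{Lemma}
\label{lem-step}
If $|I|\geq 3$, then there is a set $I'\subseteq I$ with $|I'|\geq |I|/4$ and $\Phi(I')\leq\Phi(I)-\delta/2$.
\end{Lemma}

\begin{proof}
Fix $u_0\in I$. Call a subset of $I$ {\em large} if it has more than $|I|/2$ elements, or if it has exactly $|I|/2$ elements and contains~$u_0$. Any two large sets intersect, and one of any two complementary sets is large. A set with at most one element is not large.

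Let $I(v,a)=\{u\in I\colon\varphi_u(v)=a\}$. Suppose that every $v\neq z$ has a color $\varphi(v)$ for which $I(v,\varphi(v))$ is large. Since large sets intersect, $\varphi$ is a proper coloring of $G-z$. It does not use color $3$ on~$N$, because $|I(v,3)|\leq 1$ for $v\in N$. Giving $z$ color~$3$, we obtain a proper $3$-coloring of~$G$, a contradiction.

So there is a vertex $v\neq z$ for which none of the three sets $I(v,a)$ is large. These sets are all nonempty, and each has at most $|I|/2$ elements. Hence the two largest of them, say $I(v,a)$ and $I(v,b)$, have at least $|I|/4$ elements each.

Let $w\neq z$ be a neighbor of~$v$. For $u\in I(v,c)$ we have $\varphi_u(w)\neq c$, so $\Lambda_I(w)$ contains $a$ or~$b$. By symmetry, we may assume that $a\in\Lambda_I(w)$ for at least $(\delta-1)/2$ such neighbors~$w$. Put $I'=I(v,a)$. On passing from $I$ to~$I'$, each of these neighbors loses color~$a$, the vertex $v$ loses two colors, and no vertex gains a color. So $\Phi$ decreases by at least $\delta/2$.
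\end{proof}

Start with $I=N$ and apply Lemma~\ref{lem-step} until at most two elements remain. If this takes $t$ steps, then $\Delta/4^t\leq 2$ and $t\delta/2\leq 2n$. Consequently,
$$
\delta\log\frac\Delta2\leq 2t\delta\leq 8n.
$$
If $\delta\geq n/\log n$, then $\log(\Delta/2)\geq(1-o(1))\log n$, which gives the second assertion.
\qed

\section{Proof of Theorem~\ref{th-five}}
\label{sec-five}

With four colors available, the trees can be replaced by odd cycles matched to independent sets. This device comes from Toft's dense $4$-critical graphs~\cite{toft70}. We arrange five copies of it cyclically.

Write $n=10q+5$, where $q\geq 2$ is even. For each $j\in\mathbb Z_5$ take an odd cycle $A_j=u_{j,0}u_{j,1}\dots u_{j,q}$ and an independent set $W_j=\{w_{j,1},\dots,w_{j,q}\}$. Let $P_j$ be the path $A_j-u_{j,0}$. The graph $F$ is obtained by adding, for every~$j$,
\begin{itemize}
\item all edges between $A_j$ and $W_{j+1}$;
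\item the edges $u_{j,t}w_{j,t}$ for $1\leq t\leq q$;
\item the edges from both ends of $P_j$ to $w_{j+2,1}$;
\item the edge $w_{j,2}w_{j+2,2}$.
\end{itemize}

Suppose that $F$ has a proper $4$-coloring. The cycle $A_{j-1}$ uses at least three colors, so all vertices of $W_j$ have the same color~$\gamma_j$. By the last kind of edges, $\gamma_j\neq\gamma_{j+2}$. If $\gamma_j$, $\gamma_{j+1}$, $\gamma_{j+2}$ were distinct, then $P_j$ would alternate between the two colors other than $\gamma_j$ and~$\gamma_{j+1}$. Since $q$ is even, one of its ends would have color~$\gamma_{j+2}$, which is impossible. So for every $j$ exactly one of the equalities $\gamma_j=\gamma_{j+1}$ and $\gamma_{j+1}=\gamma_{j+2}$ holds. This cannot happen around a cycle of length~$5$. Thus $F$ is not $4$-colorable.

Next we show that every edge between $A_j$ and~$W_{j+1}$, except possibly $u_{j,0}w_{j+1,1}$, is critical. By symmetry, it suffices to consider $e=uw_{0,t}$ with $u\in A_4$ and $(u,t)\neq(u_{4,0},1)$. Put
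$$
s=\begin{cases}
2, & u=u_{4,0};\\
3, & t=1;\\
4, & \text{otherwise.}
\end{cases}
$$
Give $u$ and $w_{0,t}$ color~$s$. Give the remaining vertices of $W_0,W_1,W_2,W_3,W_4$ the colors $1,2,3,3,1$, respectively. The edges $w_{j,2}w_{j+2,2}$ are properly colored, since $s\neq 3$ when $t=2$. The cycles are colored as follows.
\begin{itemize}
\item In $A_0$, give $u_{0,t}$ color $1$ and $u_{0,0}$ color~$3$. Color the two (possibly empty) parts of $P_0-u_{0,t}$ by $4,3,4,\dots$, starting from the ends of~$P_0$. Color $2$ is not used, color $1$ is used only at~$u_{0,t}$, and the ends of $P_0$ avoid color~$3$.
\item In $A_1$, color $P_1$ alternately by $1$ and~$4$, and give $u_{1,0}$ color~$2$.
\item In $A_2$, color $P_2$ alternately by $2$ and~$4$, and give $u_{2,0}$ color~$1$.
\item In $A_3$, color $P_3$ alternately by $2$ and~$4$, and give $u_{3,0}$ color~$3$. The common neighbor $w_{0,1}$ of the ends of $P_3$ has color $1$ or~$3$.
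\item In $A_4$, color the path $A_4-u$ alternately by the two colors of $\{2,3,4\}\setminus\{s\}$. If $u\neq u_{4,0}$, do this so that $u_{4,0}$ gets color~$2$. Then $u_{4,0}$ has color $2$ in all cases, so the ends of $P_4$ avoid the color of~$w_{1,1}$.
\end{itemize}
In this coloring, $e$ is the only monochromatic edge.

Hence every vertex of $F$ lies on at least $q-1\geq 1$ critical edges. By Lemma~\ref{lem-crit}, the graph $F$ has a spanning $5$-critical subgraph with minimum degree at least $q-1=(n-15)/10$.
\qed

\begin{thebibliography}{99}

\bibitem{bloom} T.\,F. Bloom, Erd\H os problems, \texttt{www.erdosproblems.com}.

\bibitem{bogdanov} I.\,I. Bogdanov, Examples of topologically highly chromatic graphs with locally small chromatic number, arXiv:1311.2844.

\bibitem{dirac} G.\,A. Dirac, A property of 4-chromatic graphs and some remarks on critical graphs, J. London Math. Soc. 27 (1952), 85--92.

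\bibitem{dmp} A.\,A. Dobrynin, L.\,S. Mel'nikov, and A.\,V. Pyatkin, Erd\H os regular graphs of even degree, Discuss. Math. Graph Theory 27 (2007), 269--279.

\bibitem{edwards} K. Edwards, The complexity of colouring problems on dense graphs, Theoret. Comput. Sci. 43 (1986), 337--343.

\bibitem{erdos} P. Erd\H os, Some of my favorite solved and unsolved problems in graph theory, Quaestiones Math. 16 (1993), 333--350.

\bibitem{gl} D. Greenwell and L. Lov\'asz, Applications of product colouring, Acta Math. Acad. Sci. Hungar. 25 (1974), 335--340.

\bibitem{jt} T.\,R. Jensen and B. Toft, Graph Coloring Problems, Wiley, New York, 1995.

\bibitem{lovasz} L. Lov\'asz, Kneser's conjecture, chromatic number, and homotopy, J. Combin. Theory Ser.~A 25 (1978), 319--324.

\bibitem{lmy} C. Luo, J. Ma, and T. Yang, On the maximum number of edges in $k$-critical graphs, Combin. Probab. Comput. 32 (2023), 900--911.

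\bibitem{sim} M. Simonovits, On colour-critical graphs, Studia Sci. Math. Hungar. 7 (1972), 67--81.

\bibitem{toft70} B. Toft, On the maximal number of edges of critical $k$-chromatic graphs, Studia Sci. Math. Hungar. 5 (1970), 461--470.

\bibitem{toft72} B. Toft, Two theorems on critical 4-chromatic graphs, Studia Sci. Math. Hungar. 7 (1972), 83--89.

\end{thebibliography}

\end{document}
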